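\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\rv}{\operatorname{rv}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\ACVF}{\mathrm{ACVF}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\BB}{\mathcal B}
\newcommand{\U}{\mathbb U}
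\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\ol}{\overline}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\tq}{\mathsf q}
\newcommand{\tr}{\mathsf r}

\title{Imaginaries in tame valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Model theory, tame valued fields, classification of imaginaries, wild ramification}

\begin{document}

\begin{abstract}
We classify the imaginaries of separably tame valued fields of positive residue characteristic and finite imperfection degree, with a $p$-basis named and no further restriction on the residue field or the value group. Over a definable module algebraic over it, every imaginary is internal to the leading term structure. For Kaplansky fields we obtain an Ax--Kochen--Ershov principle for weak elimination of imaginaries, in explicit sorts. In general, wild ramification creates new imaginaries: the Hahn field $\F_p((t^{\Q}))$ eliminates imaginaries geometrically, but not weakly, in the geometric sorts.
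\end{abstract}

\maketitle

\section{Introduction}

The theorems of Ax--Kochen and Ershov reduce the first order theory of a henselian valued field of residue characteristic $0$ to its residue field and value group. Quotients of definable sets, or \emph{imaginaries}, are harder to control. Haskell, Hrushovski and Macpherson \cite{HHM} proved that the theory $\ACVF$ of algebraically closed valued fields eliminates them in the \emph{geometric sorts}: the field, the spaces $S_n$ of lattices $L\subseteq K^n$, and the unions $T_n$ of their reductions $L/\m L$. Real closed and $p$-adic fields followed \cite{Mel,HMR}. Ax--Kochen--Ershov principles for imaginaries were then established for large classes of henselian fields of characteristic $0$ by Hils and Rideau-Kikuchi \cite{HRK}, Vicar\'ia \cite{Vic}, and Rideau-Kikuchi and Vicar\'ia \cite{RKV}.

In positive characteristic, Hils, Kamensky and Rideau \cite{HKR} showed that the geometric sorts suffice for separably closed valued fields of finite imperfection degree, once a $p$-basis is named. Gonz\'alez Leandro \cite{GL} recently treated perfect bounded PAC fields with valuations. To our knowledge, no classification has appeared for a henselian field of characteristic $p$ which is not separably closed.

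We give one for the \emph{separably tame} fields, those henselian fields whose wild inertia group is trivial. Their elementary theory is governed by the theorems of Kuhlmann \cite{Kuh} and Kuhlmann--Pal \cite{KP}. They include the separably closed valued fields and all Hahn fields $k((t^\Gamma))$ with $k$ perfect of characteristic $p$ and $\Gamma$ $p$-divisible.

\medskip

Throughout, $K$ is a non-trivially valued separably tame field of residue characteristic $p>0$. Its characteristic may be $0$. If it is $p$, we assume that the imperfection degree is finite and we name a $p$-basis. We write $\OO$ for the valuation ring, $\m$ for its maximal ideal, $k$ for the residue field, $\Gamma$ for the value group, and $\RV=K^\times/(1+\m)$.

A \emph{split module} is a subset $\Lambda=I_1e_1\oplus\dots\oplus I_ne_n$ of $K^n$, where $(e_i)$ is a basis and the $I_i$ are definable $\OO$-submodules of $K$. We identify it with its code. Its \emph{reduction} $\Lambda/\m\Lambda$ is a $k$-vector space of some dimension $d\leq n$. Let $Z$ be a set with an action of $\GL_d(k)$, both interpretable without parameters in the structure induced on $\RV$. An \emph{$\RV$-linear imaginary} is a pair consisting of a split module $\Lambda$ and a point of
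\[
Z[\Lambda]=\bigl(\{\text{bases of }\Lambda/\m\Lambda\}\times Z\bigr)/\GL_d(k).
\]
These sorts are modelled on the linear imaginaries of \cite{Hru12,HRK,RKV} and the stabilizer sorts of \cite{Vic}.

Our first result concerns \emph{Kaplansky} fields, for which $k$ has no finite extension of degree divisible by $p$.

\begin{theoremA}[Theorem \ref{T:Kap}]
If $K$ is Kaplansky, it weakly eliminates imaginaries down to the $\RV$-linear imaginaries. If $k$ is algebraically closed, the split modules and $\Gamma^{\eq}$ suffice.
\end{theoremA}

By \cite{AJ}, this covers every non-trivially valued NIP henselian field of characteristic $p$ and finite imperfection degree. When $k$ is algebraically closed and $\Gamma$ is divisible, Theorem A and the coding of finite sets give back the elimination theorem of \cite{HKR}.

For other tame fields, the type of a tuple is no longer determined by leading terms. For instance, on $\F_p((t^\Q))$ the constant coefficient is a definable function, since its kernel is $\{y^p-y\}$. Our main result is that all imaginaries are nevertheless accounted for by modules and by $\RV$.

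\begin{theoremB}[Theorem \ref{T:main}]
Every imaginary $e$ of $K$ belongs to an $\RV$-internal set defined over a split module which is algebraic over $e$. If $K$ has finitely many separable extensions of each degree, then $e$ is interalgebraic with an $\RV$-linear imaginary.
\end{theoremB}

Theorem B does not provide an explicit list of sorts for weak elimination. The sorts of Theorem A are not enough, already in the simplest example.

\begin{theoremC}[Theorem \ref{T:Hahn}]
In $\F_q((t^\Q))$, every imaginary is interalgebraic with a tuple from the geometric sorts. However, weak elimination of imaginaries fails for these sorts and for the $\RV$-linear imaginaries, even over a model.
\end{theoremC}

The offending imaginaries form a quotient of $K^\times$ by the kernel of an Artin--Schreier character of a group of $1$-units.

\medskip

We follow the approach through definable types of Hrushovski \cite{Hru14}, Johnson \cite{Joh} and Rideau \cite{Rid}, also used in \cite{HKR,HRK}. The first step is to find a definable quantifier free type in a given equivalence class. Our argument descends through balls as in \cite{Rid,HRK}, but it takes place in valued vector spaces. It needs no preparation theorem and, unlike these papers, no elimination of $\exists^\infty$ in $k$.

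The main difficulty is the second step. Once leading terms are fixed, the completions of this type correspond to lifts of a tame Galois action through the wild inertia group of a function field. In the Kaplansky case all lifts are conjugate. In general they are not, and the wild covers which matter for an equivalence class depend a priori on a representative of the class. We choose the representative generically and use a tensor product of valued fields to show that one countable family of covers works for all conjugate classes at once (Proposition \ref{P:control}).

The paper is organized as follows. Section \ref{S:prelim} collects facts on ramification and on tame fields. Section \ref{S:galois} describes types in terms of Galois actions. In Section \ref{S:density} we construct definable types and code them by modules. Theorems A and B are proved in Section \ref{S:imag}, and Theorem C in Section \ref{S:Hahn}.

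\section{Preliminaries}\label{S:prelim}

\subsection{Imaginaries}

The closures $\dcl$ and $\acl$ are taken in $T^{\eq}$. \emph{Weak elimination} down to some sorts means that every imaginary $e$ is definable over a tuple from these sorts which is algebraic over $e$. A definable set is \emph{$\RV$-internal} if it is the image of a subset of some $\RV^m$ under a map definable with parameters. As usual, we assume that saturated models exist.

\begin{fact}[{\cite[Appendix]{CH}}]\label{F:se}
Let $M$ be saturated, $D$ a stably embedded $\emptyset$-definable set, and $B$ small. The realizations in $M$ of a type over $B\cup D(M)$ form one orbit under $\Aut(M/B\cup D(M))$. An imaginary is definable over $B\cup D(M)$ if its orbit is a point, and algebraic over it if its orbit is small.
\end{fact}

\subsection{Valued fields}

All valued fields $F$ have residue characteristic $p$ and come with an extension of the valuation $v$ to the algebraic closure $\ol F$. We write $F^h$ for the henselization and $F^{\perf}$ for the perfect hull. The structure $\RV(F)$ includes the sequence $1\to k(F)^\times\to\RV(F)\to\Gamma(F)\to0$, the field $k(F)$ and the order on $\Gamma(F)$. It consists of the non-zero homogeneous elements $\rv(x)$ of the graded field $\gr F=\bigoplus_\gamma F_{\geq\gamma}/F_{>\gamma}$.

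We use the standard theory of graded fields, in which transcendence, separability and linear disjointness behave as for fields \cite{HW,Tem}. In particular $\gr\ol F$ is an algebraic closure of $\gr F$, so embeddings of $\RV$-structures extend to algebraic closures.

Let $G_F$ be the group of valued field automorphisms of $\ol F$ over $F$, that is, the absolute Galois group of $F^h$. The \emph{wild inertia group} $W_F$ is the subgroup acting trivially on $\RV(\ol F)$.

\begin{fact}[Ramification theory, see \cite{EP,HW}]\label{F:ram}\mbox{}
\begin{enumerate}
\item $W_F$ is a pro-$p$ group and $G_F/W_F=\Aut(\RV(\ol F)/\RV(F))$.
\item Let $\theta:F\to F'$ be an embedding, and $g:\RV(\ol F)\to\RV(\ol{F'})$ an embedding which agrees with $\theta$ on $\RV(F)$. Then $\theta$ extends to an embedding $\ol F\to\ol{F'}$ inducing $g$.
\item The wild inertia group of a finite Galois extension $L/F^h$ has order equal to the defect times the inseparable degree of $\gr L/\gr F$.
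\end{enumerate}
\end{fact}

\begin{lemma}\label{L:abh}
Let $K_0\subseteq K_1$ be algebraically closed and let $t$ be a tuple with $\rv(t)$ algebraically independent over $\gr K_1$. Then the restriction map $W_{K_1(t)}\to W_{K_0(t)}$ is onto.
\end{lemma}

\begin{proof}
We may assume that $t$ is finite. Let $L/K_0(t)^h$ be finite and Galois. It is defectless by the generalized stability theorem \cite{Kuh10}. So the order $d$ of its wild inertia group is the inseparable degree of $\gr L/\gr K_0(t)$. Since $\gr K_0$ is algebraically closed, $\gr L$ and $\gr K_1$ are linearly disjoint over it. Hence $\gr L\cdot\gr K_1$ has inseparable degree $d$ over $\gr K_1(t)$. The wild inertia group of $L\cdot K_1(t)^h$ over $K_1(t)^h$ therefore has order at least $d$, and it embeds in that of $L$.
\end{proof}

A \emph{valuation} $w$ on an $F$-vector space takes values in $\Delta\cup\{\infty\}$, where $\Delta$ is a totally ordered set with a strictly monotone action of $\Gamma(F)$. It satisfies $w(cx)=v(c)+w(x)$ and $w(x+y)\geq\min(w(x),w(y))$, and it may have a kernel. We identify it with the preorder it induces. A basis $(e_i)$ is a \emph{valuation basis} if $w(\sum c_ie_i)=\min_i w(c_ie_i)$ for all $c_i$. Such bases exist in finite dimension when $F$ is maximally complete (see \cite[Chapter 12]{HHM2}). An extension $H/F$ is \emph{separated} if all finite dimensional $F$-subspaces of $H$ have valuation bases.

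\begin{lemma}\label{L:tensor}
Let $K_0$ be algebraically closed, $H/K_0$ separated, and $\Omega/K_0$ any extension. Embed $\Gamma(H)$ and $\Gamma(\Omega)$ over $\Gamma(K_0)$ in one ordered group. There is a unique valuation on $\Omega\otimes_{K_0}H$, with values in this group and extending the given ones, for which $\gr\Omega$ and $\gr H$ are linearly disjoint over $\gr K_0$. Automorphisms of $\Omega$ and $H$ over $K_0$ which act trivially on $\RV$ induce an automorphism of the compositum acting trivially on $\RV$.
\end{lemma}

\begin{proof}
If $(e_i)$ is a valuation basis of a subspace of $H$, linear disjointness forces $v(\sum c_i\otimes e_i)=\min(v(c_i)+v(e_i))$. This formula does not depend on the basis, and defines a norm with graded ring $\gr\Omega\otimes_{\gr K_0}\gr H$. That ring is a domain because $\gr K_0$ is algebraically closed, so the norm is multiplicative. The last assertion is read off the graded ring.
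\end{proof}

We call this the \emph{tensor valuation}.

\subsection{Separably tame fields}

A non-trivially valued field $N$ is \emph{separably tame} if it is henselian and $W_N=1$. Then $k(N)$ is perfect, $\Gamma(N)$ is $p$-divisible, and $G_N$ acts faithfully on $\RV(\ol N)$ with fixed set $\RV(N)$. It is Kaplansky exactly when $G_N$ has order prime to $p$.

Let $b$ be the tuple of constants for the $p$-basis. A \emph{$b$-field} is a valued field in which $b$ is a $p$-basis, and a \emph{tame $b$-field} is a separably tame one. Embeddings fix $b$, so extensions of $b$-fields are separable. If $F$ is a $b$-field, so are its separable algebraic extensions, and so is $F(t^{1/p^\infty})$ for $t$ algebraically independent. Write $x=\sum_I\lambda_I(x)^pb^I$. As in \cite{HKR}, we replace a tuple $x$ by the countable tuple $x^\lambda$ of its images under all iterates of the $\lambda_I$. Then $F\gen x=F(x^\lambda)$ is a $b$-field. In characteristic $0$ every valued field counts as a $b$-field, and $t^{1/p^\infty}$, $x^\lambda$ and $F^{\perf}$ stand for $t$, $x$ and $F$.

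\begin{fact}[\cite{Kuh,KP}]\label{F:AKE}
Let $N\subseteq N'$ be tame $b$-fields. If $k(N)$ and $\Gamma(N)$ are existentially closed in $k(N')$ and $\Gamma(N')$, then $N$ is existentially closed in $N'$. If they are elementary substructures, then $N\preceq N'$.
\end{fact}

\begin{lemma}\label{L:lift}
Let $N$ be a tame $b$-field.
\begin{enumerate}
\item Every extension of $G_N$ by a pro-$p$ group splits.
\item Let $\pi:H'\to H$, $\rho:G_N\to H'$ and $\varphi:G_N\to H$ be morphisms of profinite groups, and $U$ a closed normal pro-$p$ subgroup of $H'$. Assume $\varphi(\tau)\in\pi(\rho(\tau)U)$ for all $\tau$. Then $\varphi=\pi\varphi'$ for a morphism $\varphi'$ congruent to $\rho$ modulo $U$.
\item Some elementary extension of $N$ has a maximally complete perfect hull.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G_N$ is an extension of the Galois group of a field of characteristic $p$ by a group of order prime to $p$. So its $p$-cohomological dimension is at most $1$, which gives (1) by \cite[I.3.4]{Ser}. For (2), apply (1) to the group of pairs $(\tau,\tau')$ with $\tau'\in\rho(\tau)U$ and $\pi(\tau')=\varphi(\tau)$.

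For (3), let $L$ be a maximal immediate extension of $N^{\perf}$. It is perfect and tame. Let $t$ be a transcendence basis of $L/N$, and $N^*$ the separable closure of $N(t^{1/p^\infty})$ in $L$. Then $N^*$ is a tame $b$-field with perfect hull $L$, and $N\preceq N^*$ by Fact \ref{F:AKE}.
\end{proof}

\section{Galois actions and types}\label{S:galois}

The following consequence of Fact \ref{F:AKE} allows an arbitrary subfield as a base. The use of complements to the wild inertia group goes back to Kuhlmann, Pank and Roquette \cite{KPR}. For finite residue fields, related elimination results appear in \cite{AB}.

Let $N_1,N_2$ be tame $b$-fields and $g:\RV(\ol{N_1})\to\RV(\ol{N_2})$ an embedding which maps $\RV(N_1)$ into $\RV(N_2)$. The rule $g\circ g^*(\tau)=\tau\circ g$ defines a morphism $g^*:G_{N_2}\to G_{N_1}$.

\begin{proposition}\label{P:elem}
Assume that $g$ induces elementary embeddings $k(N_1)\to k(N_2)$ and $\Gamma(N_1)\to\Gamma(N_2)$. Let $F\subseteq N_1$ be a $b$-field and $\theta:\ol F\to\ol{N_2}$ an embedding, with $\theta(F)\subseteq N_2$, which agrees with $g$ on $\RV(\ol F)$. If $\theta\circ g^*(\tau)=\tau\circ\theta$ on $\ol F$ for all $\tau\in G_{N_2}$, then $\theta|_F\cup g|_{\RV(N_1)}$ is elementary.
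\end{proposition}

\begin{proof}
Identify $\ol F$ with its image. Taking ultrapowers of $N_1$, $N_2$ and $g$, we may assume that $N_1$ is $\aleph_1$-saturated. As $\RV(N_1)$ is $p$-divisible, there is a tuple $t=(t_i)_{i\in I}$ with $F(t^{1/p^\infty})\subseteq N_1$ such that $\rv(t)$ is a transcendence basis of $\gr N_1$ over $\gr F$. Let $E$ be the relative algebraic closure of $F(t^{1/p^\infty})$ in $N_1$. It is a henselian $b$-field, $G_{N_1}\to G_E$ is onto, and $\RV(\ol E)=\RV(\ol{N_1})$. So $W_E=1$ and $\RV(E)=\RV(N_1)$, and hence $E\preceq N_1$.

Choose $u_i\in N_2$ with $\rv(u_i)=g(\rv(t_i))$. Adjoin to $N_2$ elements $\varepsilon_i$ whose values are positive, linearly independent, and infinitesimal with respect to $\Gamma(N_2)$. Put $t_i'=u_i(1+\varepsilon_i)$ and $H=N_2(t')$. Choosing compatible roots of the $\rv(\varepsilon_i)$, we get
\[
\RV(\ol H)=\RV(\ol{N_2})\times\Q^{(I)}.
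\]
By Lemma \ref{L:lift}(1), there is a morphism $\rho:G_{N_2}\to G_H$ such that $\rho(\tau)$ acts as $\tau$ on the first factor and trivially on the second.

Since $\rv(t')=g(\rv(t))$, the map $t\mapsto t'$ is an isomorphism of valued fields $\ol F(t)\to\ol F(t')$. By Fact \ref{F:ram}(2) it extends to $\theta':\ol E\to\ol{F(t')}$ inducing $g$. Let $\varphi(\tau)=\theta'g^*(\tau)\theta'^{-1}\in G_{F(t')}$. The automorphisms $\varphi(\tau)$ and $\rho(\tau)$ agree on $\ol F$, on $t'$ and on $\RV(\ol{F(t')})$. So on $\ol{F(t')}$ they differ by an element of $W_{\ol F(t')}$.

Every such element extends to $W_H$. Indeed, let $v'$ be the coarsening of $v$ on $\ol H$ which kills the infinitesimals. It is equivalent to $v$ on $\ol{N_2}$ and on $\ol{F(t')}$, and the $v'$-leading terms of the $t'_i$ are algebraically independent over $\gr\ol{N_2}$. So Lemma \ref{L:abh} applies to $v'$, and the wild inertia group of $v'$ is contained in that of $v$.

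By Lemma \ref{L:lift}(2), $\varphi$ lifts to $\varphi':G_{N_2}\to G_H$, congruent to $\rho$ modulo $W_H$. Let $L$ be the fixed field of its image in the separable closure of $N_2(t'^{1/p^\infty})$. The image meets $W_H$ trivially, so $L$ is a tame $b$-field. It contains $N_2$ and $\theta'(E)$, and $\RV(L)=\RV(N_2)\times\Q^{(I)}$.

The group $\Gamma(N_2)$ is dense, so it has divisible infinitesimals in an elementary extension. It is therefore existentially closed in $\Gamma(L)$. By Fact \ref{F:AKE}, $L$ embeds over $N_2$ in some $N_2'\succeq N_2$. The resulting embedding $E\to N_2'$ extends $\theta|_F$ and induces $g$ on $\RV(E)$. It is elementary by Fact \ref{F:AKE} again.
\end{proof}

From now on $\U$ is a large saturated elementary extension of $K$, and $G=G_\U$. A \emph{model} is a small elementary substructure of $\U$.

\begin{corollary}\label{C:se}
The sets $\RV$, $k$ and $\Gamma$ are stably embedded, and their structure with parameters is the pure one. A definable family of subsets of $k^m$ indexed by $\Gamma^l$ has finitely many members. The group $\Gamma$ eliminates $\exists^\infty$.
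\end{corollary}

\begin{proof}
Let $M$ be a model and $g$ an automorphism of $\RV(\U)$ over $\RV(M)$. Extend $g$ to $\RV(\ol\U)$. As $G\to G_M$ is onto, we may arrange that $g$ is the identity on $\RV(\ol M)$. By Proposition \ref{P:elem}, $\mathrm{id}_M\cup g$ is elementary. Hence every $M$-definable subset of $\RV^m$ is definable in the structure $\RV$ over $\RV(M)$. By saturation the sequence $k^\times\to\RV\to\Gamma$ splits in $\U$, so $\RV(\U)$ is a reduct of the product of $k$ and $\Gamma$. This gives the first two assertions.

For the last one we use the quantifier elimination of \cite{ClHa}. A formula $\phi(x,y)$, with $x$ a single variable, is a finite disjunction of formulas $\exists\vartheta\,(\xi(\vartheta)\wedge\psi(x,y,\vartheta))$, where $\vartheta$ ranges over auxiliary sorts. Here $\psi$ is a conjunction of congruences with fixed moduli, of comparisons of linear terms modulo convex subgroups given by $\vartheta$, and of their negations. Let $n$ be a multiple of the moduli. Suppose that $x$ satisfies $\psi$, and solves none of the finitely many non-trivial linear equations arising from its terms. Since $\Gamma$ is dense, $x+n\varepsilon$ satisfies $\psi$ for all small $\varepsilon>0$. So the finite sets $\phi(\Gamma,y)$ have bounded size.
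\end{proof}

In the Kaplansky case we recover the known elimination of field quantifiers \cite{Kuh94,SM}.

\begin{corollary}\label{C:Kap}
Assume that $K$ is Kaplansky. Let $\theta:F\to F'$ be an isomorphism of small $b$-subfields of $\U$, and $g$ an automorphism of $\RV(\U)$ which agrees with $\theta$ on $\RV(F)$. Then $\theta\cup g$ is elementary.
\end{corollary}

\begin{proof}
Extend $g$ and $\theta$ compatibly to algebraic closures. The morphisms $\tau\mapsto g^*(\tau)|_{\ol F}$ and $\tau\mapsto\theta^{-1}\tau\theta$ from $G$ to $G_F$ are congruent modulo $W_F$. Since $G$ has order prime to $p$, they are conjugate under $W_F$, by the Schur--Zassenhaus theorem. Compose $\theta$ with a conjugating element and apply Proposition \ref{P:elem}.
\end{proof}

\begin{definition}
Let $F\subseteq\U$ be a small $b$-field and $\rho_F:G\to G_F$ the restriction map. A \emph{twist} of $F$ is a morphism $\varphi:G\to G_F$ congruent to $\rho_F$ modulo $W_F$. An embedding $\iota:\ol F\to\ol\U$ \emph{realizes} $\varphi$ if $\iota(F)\subseteq\U$, $\iota$ is the identity on $\RV(\ol F)$, and $\tau\iota=\iota\varphi(\tau)$ for all $\tau\in G$.
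\end{definition}

\begin{proposition}\label{P:twist}\mbox{}
\begin{enumerate}
\item If $\iota$ and $\iota'$ realize the same twist, then $\iota(F)$ and $\iota'(F)$ have the same type over $\RV(\U)$.
\item If $F$ contains a model $M$, every twist of $F$ is realized by an embedding which is the identity on $\ol M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is Proposition \ref{P:elem} for $\theta=\iota'\iota^{-1}$ and $g=\mathrm{id}$.

For (2), let $N\supseteq F$ be a model such that the twist $\varphi$ factors through $G_N$. Let $t$ in $N$ lift a transcendence basis of $\gr N$ over $\gr F$, and put $F_1=F(t^{1/p^\infty})$. Then $\RV(\ol{F_1})=\RV(\ol N)$. An element of $W_F$ extends to $\ol F(t)$ by fixing $t$, and then to $W_{F_1}$ by Fact \ref{F:ram}(2). So Lemma \ref{L:lift}(2) lifts $\varphi$ to $\varphi':G_N\to G_{F_1}$, acting naturally on $\RV(\ol N)$. The fixed field $N'$ of its image in the separable closure of $F_1$ is a tame $b$-field containing $F$, with $\RV(N')=\RV(N)$.

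Since $W_M=1$, the automorphism $\varphi'(\tau)$ acts as $\tau$ on $\ol M$. By Proposition \ref{P:elem} over the base $M$, there is an elementary embedding $N'\to\U$ which is the identity on $M$ and on $\RV(N)$. Extend it to $\iota:\ol{N'}\to\ol\U$ inducing the identity on $\RV(\ol N)$. Then $\iota$ is the identity on $\ol M$. Moreover $\iota^{-1}\tau\iota=\varphi'(\tau)$, because both are elements of $G_{N'}$ with the same action on $\RV$.
\end{proof}

\section{Definable types and density}\label{S:density}

\subsection{The density theorem}

\begin{proposition}\label{P:dense}
Let $M$ be an uncountable saturated model, $B=\acl(B)\subseteq M^{\eq}$ countable, and $X$ a non-empty $B$-definable set. For $x\in X$, let $w_x$ be a valuation on $\bigcup_n\U^n$ whose restriction to each $\U^n$ is $B$-definable uniformly in $x$. Then there is $x\in X(\U)$ such that the restriction of $w_x$ to $M^n$ is $B$-definable for every $n$.
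\end{proposition}

\begin{proof}
In this proof, parameters are taken in $M$. A \emph{$\Gamma$-family} is a definable family of sets indexed by a definable subset of a power of $\Gamma$. Call a consistent partial type $\pi(x)$ over $M$ \emph{moderate} if it is axiomatized by countably many $B$-definable families of formulas and satisfies the following condition.
\begin{itemize}
\item[$(*)$] For every $\Gamma$-family $(S_\gamma)$ and every definable map $h$ to a power of $k$, there is a finite definable partition of the index set such that the set of types over $M$ of $h(x)$, for $x\models\pi\cup\{x\in S_\gamma\}$, depends only on the piece containing $\gamma$.
\end{itemize}
Taking $h$ constant, we see that the set of $\gamma$ for which $S_\gamma$ is consistent with $\pi$ is definable. The type $\{x\in X\}$ is moderate by Corollary \ref{C:se}. Condition $(*)$ is preserved when we add to $\pi$:
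\begin{enumerate}
\item[(a)] a downward directed $\Gamma$-family $(T_\delta)$, for instance a single formula;
\item[(b)] any set of formulas in $h_0(x)$, where $h_0$ is a definable map to a power of $k$.
\end{enumerate}
For (a), apply $(*)$ to $(S_\gamma\cap T_\delta)$ and intersect over $\delta$, using compactness. The result depends only on which pieces contain a pair $(\gamma,\delta)$. For (b), apply $(*)$ to the map $(h,h_0)$.

Suppose that all realizations of a moderate type $\pi$ induce the same $B$-definable valuation $w$ on $V=M^n$. By induction, it suffices to extend $\pi$ to a moderate type with the same property for $M^{n+1}=V\oplus Mu$.

We consider formal open and closed balls with center $\lambda\in V$ and radius $w(\mu)$, $\mu\in V$. The radius $\infty$ is allowed for closed balls. We write $u\in\bb$ for the formula $w_x(u-\lambda)>w_x(\mu)$, or $w_x(u-\lambda)\geq w_x(\mu)$ in the closed case. Two balls are formally nested or disjoint, and $w$ determines which. The finite values of $w$ form at most $n$ orbits under $\Gamma$, so the balls with a given center form a $\Gamma$-family. The \emph{children} of a closed ball of finite radius are its open subballs of the same radius. They form a finite dimensional affine space over $k$.

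Let $\BB$ be the chain of balls $\bb$ such that $\pi\vdash u\in\bb$. It is a countable union of definable subchains. If one of these is cofinal, $\BB$ is definable. If not, $\BB$ has countable cofinality, so its members have a common center by saturation, and $\BB$ is definable by $(*)$. Being $B$-invariant, $\BB$ is $B$-definable. Put
\[
\pi'=\pi\cup\{u\notin\bb\mid\bb\notin\BB\}.
\]

If $\pi'$ is consistent, it determines a $B$-definable valuation on $M^{n+1}$. Indeed, comparing $w_x(u-\lambda)$ with a value of $w$ is a question about balls. To compare $w_x(u-\lambda)+\gamma$ with $w_x(u-\lambda')$, note that either one of $w_x(u-\lambda)$ and $w_x(u-\lambda')$ equals $w(\lambda-\lambda')$, or both are smaller than $w(\lambda-\lambda')$ and they are equal.

Call a ball \emph{inner} if it is properly contained in every member of $\BB$. Only inner balls contribute to $\pi'$, so $\pi'$ is equivalent to $\pi$ if there are none. Otherwise, let $\lambda$ be the center of an inner ball. There are two cases.

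Suppose that $\BB$ does not have a closed ball as its least element. Then any two inner balls lie in a third. So $\pi'$ is obtained by excluding the inner balls centered at $\lambda$. It is consistent, and moderate by (a).

Suppose now that $\BB$ has a least element $\bb_0$, closed of radius $\delta_0$. Then $\pi'$ is obtained by excluding the children of $\bb_0$. Let $\mu_1,\dots,\mu_l$ lift a basis of $V_{\geq\delta_0}/V_{>\delta_0}$. Let $h_0(x)$ code the space of $k$-linear relations between $u-\lambda,\mu_1,\dots,\mu_l$ in the graded piece of degree $\delta_0$ for $w_x$. Membership of $u$ in a given child is a condition on $h_0(x)$. So $\pi'$ is moderate by (b), provided it is consistent.

If it is inconsistent, $\pi$ forces $u$ into finitely many children of $\bb_0$. At least two of them are consistent with $\pi$, as no child belongs to $\BB$. The consistent ones are algebraic over $B$, hence belong to $B$. We choose one of them, $\mathfrak c_0$, and start again with $\pi\cup\{u\in\mathfrak c_0\}$.

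This process stops. Otherwise we obtain closed balls $\bb_i$ of increasing radii $\delta_i$, with children $\mathfrak c_i\supseteq\bb_{i+1}$, such that $\pi\cup\{u\in\mathfrak c_i\}\vdash u\in\bb_{i+1}$. By saturation the $\bb_i$ have a common center $\lambda$. The set of $\delta\in w(V)$ such that $w_x(u-\lambda)=\delta$ is consistent with $\pi$ is definable by $(*)$. Its elements below $\delta_j$ are exactly $\delta_0,\dots,\delta_{j-1}$. This contradicts the elimination of $\exists^\infty$ in $\Gamma$.
\end{proof}

\subsection{Valuation bases}

Let $M$ be a model and $z$ a countable tuple from $\U$ whose quantifier free type $\tq$ over $M$ is definable. Put $H=M(z)$.

\begin{lemma}\label{L:sep}
The field $\ol H$ is separated over $M^{\perf}$ and over $\ol M$.
\end{lemma}

\begin{proof}
Let $y=(y_1,\dots,y_n)\in\ol H^{\,n}$. The $\ACVF$-type of $y$ over $H$ is isolated. So, by quantifier elimination in $\ACVF$, the condition $v(\sum c_iy_i)\geq v(\sum c_i'y_i)$ on $c,c'\in M^n$ is expressed by a quantifier free formula in $z,c,c'$. It is therefore definable in $M$. In characteristic $p$, taking powers shows that the same holds for coefficients in each $M^{1/p^j}$.

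Let $M^*\succeq M$ be as in Lemma \ref{L:lift}(3). Our definitions yield a valuation on $((M^*)^{\perf})^n$. It has a valuation basis, with entries in some $(M^*)^{1/p^j}$. By elementarity there is a valuation basis over $M^{1/p^j}$. It remains one over $M^{\perf}$, which has the same graded field. This proves the first assertion.

Let $L$ be the henselization of $H(y)^{\perf}$ and $M_1=L\cap\ol M$. Since $\U/M$ is regular, $M_1$ is finite over $M^{\perf}$, and by tameness this degree equals $[\gr M_1:\gr M]$. Let $V$ be the $M_1$-span of $y$. By the first assertion, the rank of $\gr V$ over $\gr M$ is the dimension of $V$ over $M^{\perf}$. Dividing by the degree, we see that $V$ has a valuation basis over $M_1$. The group $G_L$ fixes $\gr L$ and maps onto $G_{M_1}$, whose fixed ring in $\gr\ol M$ is $\gr M_1$. So $\gr L$ and $\gr\ol M$ are linearly disjoint over $\gr M_1$, and our basis is a valuation basis over $\ol M$.
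\end{proof}

\begin{corollary}\label{C:tensor}
If $M'\succeq M$ and $z$ realizes the extension $\tq|M'$ given by the definition of $\tq$, then the compositum of $\ol{M'}$ and $\ol H$ carries the tensor valuation over $\ol M$.
\end{corollary}

\begin{proof}
Being a valuation basis for a given subspace of $M^{1/p^j}[z]$ is a first order condition, so it persists over $M'$. Hence $\gr M'$ and $\gr H$ are linearly disjoint over $\gr M$. Their algebraic closures are then linearly disjoint over $\gr\ol M$, and Lemma \ref{L:tensor} applies.
\end{proof}

\begin{lemma}\label{L:code}
The definition of $\tq$ is interdefinable with a countable set $A$ of split modules with the following properties. Let $\sigma\in\Aut(M/A)$, extended to $H$ by fixing $z$.
\begin{enumerate}
\item If $\sigma$ fixes $\Gamma(M)$ pointwise, it fixes $\Gamma(H)$ pointwise.
\item If $\sigma$ fixes $\RV(M)$ and the reductions of the modules in $A$ pointwise, it fixes $\RV(H)$ pointwise.
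\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_1,m_2,\dots$ be the monomials in $z$. By Lemma \ref{L:sep}, for each $n$ there is a power $\ell$ of $p$ (with $\ell=1$ in characteristic $0$) such that the valuation $w(c)=v(\sum_{i\leq n}c_im_i^\ell)$ on $M^n$ has a valuation basis. These valuations together are interdefinable with $\tq$.

Fix one of them, and let $V_i$ be the span of the first $i$ standard vectors $u_1,\dots,u_i$. Suppose that $w(V_i)\neq w(V_{i-1})$. By the ultrametric inequality, the vectors of $u_i+V_{i-1}$ whose value is not in $w(V_{i-1})$ all have the same value $\delta_i$. Put $\Lambda_i=\{c\mid w(c)\geq\delta_i\}$. This module is definable from $w$, and it is split by any valuation basis. Every finite value is a translate of some $\delta_i$. Hence $w(c)\geq w(c')$ if and only if every multiple $\alpha\Lambda_i$, $\alpha\neq0$, which contains $c'$ also contains $c$. Let $A$ consist of all the $\Lambda_i$, for all $n$.

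The $\ell$-th power of a non-zero element of $M[z]$ is represented, for some $n$, by a vector $\alpha c$ with $\alpha\in M$ and $w(c)=\delta_i$. We have $w(\sigma c)=\delta_i$, which gives (1). Under the hypothesis of (2) we have $\sigma c-c\in\m\Lambda_i$, so the leading term of this power is fixed. In characteristic $p$ the group $\RV$ has no $p$-torsion, and (2) follows.
\end{proof}

\section{Imaginaries}\label{S:imag}

Fix an imaginary $e$, and a saturated model $M$ of cardinality greater than $2^{\aleph_0}$ with $e\in M^{\eq}$. Choose a $\emptyset$-definable map $f$ on a power of the field whose image contains $e$, and let $X=f^{-1}(e)$. Let $m_1,m_2,\dots$ be the monomials in $x^\lambda$.

We apply Proposition \ref{P:dense} twice, over $\acl(e)$. The valuations $w_x(c)=v(\sum c_im_i(x))$ give an $\acl(e)$-definable quantifier free type $\tq(x^\lambda)$ over $M$ which is consistent with $x\in X$. Next, for $y\in X$, let $w_y(c)$ be the value of $\sum c_{ij}m_i(y)m_j(x)$, where $x$ realizes $\tq$ over a model containing $y$ and $c$. We obtain $y\in X(\U)$ such that, when $x$ realizes $\tq$ over a model containing $M$ and $y$, the quantifier free type $\tr$ of $(y^\lambda,x^\lambda)$ over $M$ is $\acl(e)$-definable. Its restriction to $x^\lambda$ is $\tq$. We say that $a$ realizes $\tq$ when $a^\lambda$ does, and similarly for $\tr$.

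Let $A\subseteq\acl(e)$ be the set of split modules given by Lemma \ref{L:code} for $\tr$. Let $R_A$ be a countable set consisting of one basis of each of their reductions, and let $\mathcal E$ be the set of conjugates of $e$ over $A$ in $M$.

\begin{lemma}\label{L:pack}
If $e\in\dcl(A\cup R_A\cup\RV)$, there is an $\RV$-linear imaginary $s\in\acl(e)$ with $e\in\dcl(s)$. The same holds with both occurrences of $\dcl$ replaced by $\acl$.
\end{lemma}

\begin{proof}
Taking a finite direct sum of modules from $A$, we find a split module $\Lambda\in\acl(e)$, a basis $\beta_0$ of its reduction and $z_0\in\RV^m$ such that $e\in h(\Lambda,\beta_0,z_0)$. Here $h$ is a $\emptyset$-definable family of finite sets, of size at most one in the first case. For any basis $\beta$, put
\[
D_\beta=\{(g,z)\in\GL_d(k)\times\RV^m\mid e\in h(\Lambda,\beta g,z)\}.
\]
As $\RV$ is stably embedded, the sets of this form are coded in a set $Z$ interpretable in $\RV$, on which $\GL_d(k)$ acts by translation. We have $D_{\beta g}=g^{-1}D_\beta$. So the class of $(\beta,D_\beta)$ in $Z[\Lambda]$ does not depend on $\beta$, and is definable over $\Lambda e$. Any imaginary giving the same class lies in $h(\Lambda,\beta_0,z_0)$.
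\end{proof}

\subsection{Kaplansky fields}

\begin{theorem}\label{T:Kap}
If $K$ is Kaplansky, it weakly eliminates imaginaries down to the $\RV$-linear imaginaries. If $k$ is algebraically closed, it does so down to the split modules and $\Gamma^{\eq}$.
\end{theorem}

\begin{proof}
Let $a\in X$ realize $\tq$ and put $F=M\gen a$. Any $\sigma\in\Aut(M/A)$ extends to $F$ by fixing $a^\lambda$. If this extension is elementary, then $\sigma(e)=f(a)=e$.

If $\sigma$ fixes $R_A$ and $\RV(M)$, it is trivial on $\RV(F)$ by Lemma \ref{L:code}, so it is elementary by Corollary \ref{C:Kap}. We conclude by Fact \ref{F:se} and Lemma \ref{L:pack}.

Now let $k$ be algebraically closed, and assume only that $\sigma$ fixes $A$ and $\Gamma(M)$. Then it fixes $\Gamma(F)$. Extend its action on $k(F)$ to $k(\U)$. Using a splitting $\RV(\U)=k(\U)^\times\times\Gamma(\U)$, we get an automorphism $g_1$ of $\RV(\U)$ over $\Gamma(\U)$. On $\RV(F)$, the quotient $\sigma/g_1$ factors through a homomorphism $\Gamma(F)\to k(\U)^\times$, and this extends to $\Gamma(\U)$ by divisibility. So the action of $\sigma$ on $\RV(F)$ extends to an automorphism of $\RV(\U)$, and Corollary \ref{C:Kap} applies. Thus $e=h(\gamma)$ for an $A$-definable map $h$ and a tuple $\gamma$ from $\Gamma$. Over $A$, the code of $h^{-1}(e)$ is an element of $\Gamma^{\eq}$ interdefinable with $e$.
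\end{proof}

\subsection{Controlling wild ramification}

We now drop the Kaplansky hypothesis. The point of the next result is that $M_0$ is the same for all members of $\mathcal E$.

\begin{proposition}\label{P:control}
There is a countable $M_0\preceq M$, with $A\subseteq M_0^{\eq}$, having the following property. Let $a$ realize $\tq$, with $f(a)\in\mathcal E$, and let $F=M\gen a$. Let $\iota:\ol F\to\ol\U$ be an embedding over $\ol M$ realizing a twist $\varphi$. If $\varphi(\tau)$ and $\tau$ agree on $\ol{M_0\gen a}$ for all $\tau\in G$, then $f(\iota a)=f(a)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $M_0$.} Take $(y,x)$ realizing $\tr$ and put $F=M\gen x$. Let $\Omega$ be an $|M|^+$-saturated model of two-sorted $\ACVF$ containing the structure
\[
C=\bigl(\,\ol{M\gen y},\ \Gamma(\ol{M\gen{y,x}})\,\bigr).
\]
In particular $\Gamma(\ol F)\subseteq\Gamma(\Omega)$. By Lemma \ref{L:sep}, we may give $\Omega\otimes_{\ol M}\ol F$ the tensor valuation. The elements of $W_F$ are trivial on $\ol M$, so by Lemma \ref{L:tensor} and Fact \ref{F:ram}(2) the map $W_{\Omega F}\to W_F$ is onto.

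Let $D$ be the countable $b$-field generated by $y^\lambda$ and $x^\lambda$. Let $U_\Omega$ be the pointwise stabilizer of $\ol D$ in $W_{\Omega F}$, and $U_0$ its image in $W_F$. Then $W_F/U_0$ is a quotient of $W_{\Omega F}/U_\Omega$, which embeds in $G_D$. It is therefore second countable. So there are countably many elements of $\ol F$ whose common stabilizer in $W_F$ is contained in $U_0$. Choose $M_0$ so that they are algebraic over $M_0\gen x$ and $A\subseteq M_0^{\eq}$.

\emph{Step 2: a generic representative.} Let $a$, $\iota$ and $\varphi$ be as in the statement, and $e'=f(a)$. Move the tuple $y\in X$ found at the start of this section by an automorphism which stabilizes $M$, fixes $A$ and sends $e$ to $e'$. We get $y'$ with $f(y')=e'$. Choose a model $M'\succeq M$ of cardinality $|M|$ containing $y'$. Conjugating $M'$ over $M$, we may assume that its type over $Ma$ is finitely satisfiable in $M$. Then $a$ realizes $\tq|M'$, so $(y',a)$ realizes $\tr$.

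Identify $\ol{M\gen{y',a}}$ with $\ol{M\gen{y,x}}$ by an isomorphism over $M$ which sends $(y'^\lambda,a^\lambda)$ to $(y^\lambda,x^\lambda)$. Put $F'=M'\gen a$, and let $U'$ be the pointwise stabilizer of $\ol D$ in $W_{F'}$. It is normal in $G_{F'}$.

We claim that the image of $U'$ in $W_F$ contains $U_0$. By quantifier elimination in $\ACVF$, the structure $(\ol{M'},\Gamma(\ol{F'}))$ embeds in $\Omega$ over $C$. By Corollary \ref{C:tensor}, this induces an embedding of valued fields from $\ol{M'}\,\ol F$ to $\Omega\ol F$, which is the identity on $\ol F$ and on $y^\lambda$. Extend it to algebraic closures. Then $U_\Omega$ restricts into $U'$, and the claim follows.

\emph{Step 3: comparison of types.} For $\tau\in G$, the element $\rho_F(\tau)^{-1}\varphi(\tau)$ of $W_F$ fixes $\ol{M_0\gen a}$, so it lies in $U_0$. By the claim and Lemma \ref{L:lift}(2), $\varphi$ lifts to a twist $\varphi'$ of $F'$ which is congruent to $\rho_{F'}$ modulo $U'$. Let $\iota'$ realize $\varphi'$ over $\ol{M'}$.

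On $\ol D$, the embedding $\iota'$ realizes $\rho_D$. By Proposition \ref{P:twist}(1), $(y',\iota'a)$ and $(y',a)$ have the same type. Since $f(a)=f(y')$, we get $f(\iota'a)=f(y')=e'$. On $\ol F$, both $\iota$ and $\iota'$ realize $\varphi$. So $\iota a$ and $\iota'a$ have the same type over $M$, and $f(\iota a)=e'$.
\end{proof}

\begin{theorem}\label{T:main}
Every imaginary $e$ belongs to an $\RV$-internal set defined over a split module in $\acl(e)$. If $K$ has finitely many separable extensions of each degree, then $e$ is interalgebraic with an $\RV$-linear imaginary.
\end{theorem}

\begin{proof}
Let $e'\in\mathcal E$. Choose $a$ realizing $\tq$ with $f(a)=e'$, and put $F=M\gen a$. Suppose that $\sigma\in\Aut(M)$ extends to an automorphism $\tilde\sigma$ of $\ol F$ which fixes $a^\lambda$ and is trivial on $\RV(\ol F)$. Then $\varphi_\sigma(\tau)=\tilde\sigma\rho_F(\tau)\tilde\sigma^{-1}$ is a twist. Let $\iota_\sigma$ realize it over $\ol M$. The embedding $\iota_\sigma\tilde\sigma$ realizes $\rho_F$, so it is elementary on $F$. It extends $\sigma$, and hence
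\begin{equation}\label{E:conj}
f(\iota_\sigma a)=\sigma(e').
\end{equation}

Let $M_0$ be given by Proposition \ref{P:control}, and let $\sigma$ fix $M_0\cup\RV(M)$. Extend $\sigma$ to $\ol M$, trivially on $\RV(\ol M)$. This extension is the identity on $\ol{M_0}$, as $W_{M_0}=1$. The type $\tq$ is definable over $M_0$. So Corollary \ref{C:tensor}, applied to $M_0\preceq M$, and Lemma \ref{L:tensor} provide an extension $\tilde\sigma$ as above which is the identity on $\ol{M_0\gen a}$. Then $\varphi_\sigma(\tau)$ agrees with $\tau$ on that field. Proposition \ref{P:control} and \eqref{E:conj} give $\sigma(e')=e'$.

By Fact \ref{F:se}, we have $\mathcal E\subseteq\dcl(M_0\cup\RV(M))$. By compactness, some $A$-definable set containing $e$ is $\RV$-internal. It is defined over a finite direct sum of modules from $A$.

For the second assertion, take $e'=e$ and let $\sigma$ range over $\Aut(M/A\cup R_A\cup\RV(M))$. An extension $\tilde\sigma$ exists by Lemma \ref{L:code}(2) and Fact \ref{F:ram}(2). Suppose that $\varphi_\sigma$ and $\varphi_{\sigma'}$ induce the same morphism $G\to G_{M_0\gen a}$. Proposition \ref{P:control}, applied to $\iota_\sigma a$ and $\iota_{\sigma'}\iota_\sigma^{-1}$, together with \eqref{E:conj}, gives $\sigma(e)=\sigma'(e)$. Under our hypothesis, both $G$ and $G_{M_0\gen a}$ are second countable. So there are at most $2^{\aleph_0}$ such morphisms, and the orbit of $e$ is small. We conclude by Fact \ref{F:se} and Lemma \ref{L:pack}.
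\end{proof}

\subsection{Divisible value groups}

The following coding is that of \cite[\S2.6]{HHM}.

\begin{lemma}\label{L:geom}
If $\Gamma$ is divisible, split modules and the elements of their reductions are coded in the geometric sorts.
\end{lemma}

\begin{proof}
The largest subspace $V_0$ of $\Lambda$ and its span $V_1$ are coded in the field, and they determine an identification $V_1/V_0=K^r$. As $\Gamma$ is o-minimal, the image of $\Lambda$ is $\bigoplus I_je_j$ with each $I_j$ equal to $\OO$ or $\m$. So it is given by the smallest lattice $L$ containing it and a subspace of $L/\m L$. Passing to an exterior power, we may assume that this subspace is a line. Let $i$ be least such that the line lies in the image of $L\cap K^i$. The $i$-th coordinate identifies it with some $c\OO/c\m$. The inverse of this identification is a point of the reduction of $c^{-1}L$, and together with $L$ it codes the line. Finally, a coset $x+\m\Lambda$ is coded by the split module $\OO(x,1)+(\m\Lambda\times0)$.
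\end{proof}

\section{Hahn series over a finite field}\label{S:Hahn}

In this section $K=\F_q((t^\Q))$. Here $G=\widehat{\mathbb Z}$, and the $b$-fields are the perfect fields. Let $\wp(y)=y^p-y$. The group $\wp(\U)$ contains $\m$ and has index $p$ in $\U$.

Fix a model $M_0$ and $c\in M_0$ with $v(c)<0$. Let $I=\{u\mid v(u)>-v(c)/2\}$. Since $cI^2\subseteq\m$, the map $1+u\mapsto cu$ is a homomorphism $1+I\to\U/\wp(\U)$. Let $N$ be its kernel. It contains $1+c^{-1}\m$. It does not contain $1+x_0/c$, where $x_0\in\F_q\setminus\wp(\F_q)$. So $N$ has index $p$ in $1+I$.

Choose $a\in\U$ with $v(a)<\Gamma(M_0)$ and a model $M\supseteq M_0(a)$. Let $\bb=a(1+I)$. We will show that the coset $aN$ is a new imaginary.

\begin{lemma}\label{L:ball}
Let $a_1\in\bb(M)$, let $J$ be $I$ or $c^{-1}\m$, and let $a'$ be generic over $M$ in the open ball $a_1(1+J)$.
\begin{enumerate}
\item The map $W_{M(a')}\to W_{M_0(a')}$ is onto.
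\item We can choose $a'$ with the same type as $a$ over $M_0\cup\RV(\U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A proper closed subgroup of a pro-$p$ group lies in a normal subgroup of index $p$. So it suffices to show that a non-trivial Artin--Schreier extension of the tame closure of $M_0(a')$ stays non-trivial over the tame closure of $M(a')$.

The first tame closure is the union of the fields $\ol{M_0}(\alpha)^h$, where $\alpha^n=a'$ and $p\nmid n$. Such a field lies in $\ol{M_0}((\alpha^{-1}))$. So the extension is given by $\wp(y)=g(\alpha)$, where $g$ is a polynomial over $\ol{M_0}$ whose degree $d>0$ is prime to $p$. Let $g_d$ be its leading coefficient.

Write $\alpha=\alpha_1(1+u)$ with $\alpha_1\in\ol M$ and $u$ generic in $J$ over $\ol M$. Expand $g(\alpha)=\sum h_ju^j$, and put $\gamma=v(g_d\alpha_1^d)$. Since $v(\alpha_1)<\Gamma(M_0)$, we have $\gamma<\Gamma(M_0)$, $v(h_1)=\gamma$, and $v(h_j)\geq\gamma$ for all $j$. Modulo $\wp$, the element $g(\alpha)$ equals a sum $\sum_{p\nmid j}h_j'u^j$ in which
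\[
h_1'=h_1+h_p^{1/p}+h_{p^2}^{1/p^2}+\cdots
\]
still has value $\gamma$. The terms of this sum have distinct values, and $v(h_1'u)<0$. So its value is negative and not divisible by $p$ in $\Gamma(\ol M)\oplus\mathbb Zv(u)$. The extension is therefore wildly ramified over $\ol M(\alpha)$.

(2) As $\rv(a')=\rv(a)$, there is an isomorphism $\theta:\ol{M_0(a)}\to\ol{M_0(a')}$ over $M_0$, trivial on $\RV$, with $\theta(a)=a'$. Then $\theta\rho_{M_0\gen a}\theta^{-1}$ is a twist of $M_0\gen{a'}$. By (1) and Lemma \ref{L:lift}(2), it lifts to a twist of $M\gen{a'}$. Let $\iota$ realize the latter over $\ol M$. Then $\iota a'$ is generic in the same ball, and it has the required type because $\iota\theta$ realizes $\rho_{M_0\gen a}$.
\end{proof}

Let $\mathcal A$ be the group of automorphisms of $\U$ which fix $M_0$, $\RV(\U)$ and the code of $\bb$.

\begin{lemma}\label{L:fixed}
Every geometric tuple $s\in\acl(M_0\bb)$ is fixed by $\mathcal A$.
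\end{lemma}

\begin{proof}
Let $E$ be the relative algebraic closure of $M_0(a)$ in $\U$. The group $G_E$ is a quotient of $G$, so it acts faithfully on the residue field of $\ol E$. Thus $E$ is tame, with divisible value group and residue field $\F_q$. It is a model by Fact \ref{F:AKE}, and so $s$ lies in the geometric sorts of $E$.

By Lemma \ref{L:ball}(2) and Fact \ref{F:se}, some $\sigma\in\mathcal A$ sends $a$ to a point $a'$ which is generic in $\bb$ over $M$. The tuple $s'=\sigma(s)$ lies in the geometric sorts of $\ol{M_0(a')}$. It is algebraic over $M_0\bb$, so it also lies in those of $M$. Hence it is fixed by $W_{M(a')}$, and therefore by $W_{M_0(a')}$, by Lemma \ref{L:ball}(1). It follows that $s'=h(\alpha)$, where $h$ is $\ACVF$-definable over $\ol{M_0}$, $\alpha^n=a'$ and $p\nmid n$.

The element $\alpha$ is generic over $\ol M$ in the ball
\[
\bb_n=\{z\mid z^n\in\bb\text{ and }\rv(z)=\rv(\alpha)\}.
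\]
So $s'$ is the generic value of $h$ on $\bb_n$, and it is $\ACVF$-definable over $\ol{M_0}$ and $\bb_n$. Every element of $\mathcal A$ has an extension to $\ol\U$ which is trivial on $\RV(\ol\U)$. This extension fixes $\ol{M_0}$ and $\bb_n$, and hence $s'$. In particular $s=\sigma^{-1}(s')=s'$, and $\mathcal A$ fixes $s$.
\end{proof}

\begin{theorem}\label{T:Hahn}
In the theory of $\F_q((t^\Q))$, every imaginary is interalgebraic with a geometric tuple. Over any model, the theory fails to weakly eliminate imaginaries down to the geometric sorts and the $\RV$-linear imaginaries.
\end{theorem}

\begin{proof}
By Theorem \ref{T:main}, every imaginary is interalgebraic with an $\RV$-linear one. The reduction of a module is finite, and $\RV$ is definably isomorphic to $\F_q^\times\times\Gamma$. Since $\Gamma$ eliminates imaginaries, an $\RV$-linear imaginary is interalgebraic with a split module and a tuple from $\Gamma$. Lemma \ref{L:geom} gives the first assertion.

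Let $e=aN$, so that $\acl(M_0e)=\acl(M_0\bb)$. By Lemma \ref{L:fixed}, the group $\mathcal A$ fixes every geometric tuple in this set. By Lemma \ref{L:geom}, it fixes every split module in this set together with its finite reduction. So it also fixes every $\RV$-linear imaginary in this set.

Now apply Lemma \ref{L:ball}(2) with $a_1=a(1+x_0/c)$ and $J=c^{-1}\m$. We obtain an element of $\mathcal A$ which sends $a$ into $a_1N$. As $a_1N\neq aN$, it moves $e$.
\end{proof}

\end{document}
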